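# A short proof of the Alberts–Bucur theorem on counting nilpotent number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alberts and Bucur count extensions of a number field with nilpotent Galois group when the elements of minimal weight lie in a union of abelian normal subgroups. Their main theorem requires a certain point to lie in a convex hull. They verify this for some groups using subconvexity, and in general under a Lindelöf-type hypothesis. We give a short proof of the theorem from textbook results. A Cauchy–Schwarz argument then shows that the hull condition can be dropped. It uses no subconvexity bound, no information about zeros of $L$-functions, and no computation.

## 1. Introduction

### 1.1 Notation

Fix a number field $k$ with absolute Galois group $G_k$, and a nontrivial finite nilpotent group $G$ of order $d$. Let $\mu$ be the group of $d$-th roots of unity and $S$ the set of places dividing $d\infty$. For each place $v$ fix inertia and decomposition groups $I_v\subseteq G_v\subseteq G_k$, with $I_v=G_v$ if $v$ is infinite. Homomorphisms and cocycles are continuous. We write $|\mathfrak n|$ for the norm of an ideal, $s=\sigma+it$, and $x^+=\max(x,0)$.

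A *type* is an orbit of $G\times G_k$ on the nontrivial homomorphisms $y:\mu\to G$, where $G$ acts by conjugation and $G_k$ acts through $\mu$. These are the nontrivial tame ramification types of [AB]. For a normal subgroup $T$, write $\tau\subset T$ if the members of $\tau$ take values in $T$.

For $\mathfrak p\notin S$ with uniformizer $\varpi$, let $\theta_{\mathfrak p}:I_{\mathfrak p}\to\mu$ be the tame character $\gamma\mapsto\gamma(\varpi^{1/d})/\varpi^{1/d}$. Every homomorphism $\psi:G_k\to G$ satisfies $\psi|_{I_{\mathfrak p}}=y\circ\theta_{\mathfrak p}$ for a unique $y$. If $y$ is nontrivial, its orbit is the *type of $\psi$ at $\mathfrak p$*. Let $n_\tau(\psi)$ be the product of the norms of the primes of type $\tau$.

An *inertial height* is a function
$$H(\psi)=H_S(\psi)\prod_\tau n_\tau(\psi)^{w_\tau},\qquad w_\tau>0,$$
where $H_S(\psi)>0$ depends only on the conjugacy classes of $\psi|_{I_v}$ for $v\in S$. Put $a=\min w_\tau$, and call $\tau$ *minimal* if $w_\tau=a$. Let $N(X)$ count the surjections $\psi:G_k\to G$ with $H(\psi)\le X$. The discriminant attached to a transitive embedding $G\subseteq S_n$ is an inertial height, and $N(X)$ is then a constant multiple of the number of fields.

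Prescribing the conjugacy classes of $\psi|_{I_v}$ for $v\in S$ divides the surjections into finitely many families. We write
$$D(\mathbf s)=\sum_\psi\prod_\tau n_\tau(\psi)^{-s_\tau}$$
for the sum over any one family.

A surjection $\psi$ makes $G_k$ act on each type $\tau$ through $\gamma\mapsto(\psi(\gamma),\gamma)$. Let $k_y$ be the fixed field of the stabilizer of $y\in\tau$. Let $b_\tau(\psi)$ be the number of orbits, and put $b_\tau=\max_\psi b_\tau(\psi)$. If $\zeta_\tau$ is a root of unity of order $\#y(\mu)$, then $b_\tau\le[k(\zeta_\tau):k]$. Indeed, $G\times\operatorname{Gal}(k(\zeta_\tau)/k)$ is transitive on $\tau$, and the image of $G_k$ has at most this index in it.

Finally, if an $L$-function has a pole of order $b\ge0$ at $1$, put $L^*(s)=(1-1/s)^bL(s)$.

### 1.2 The theorems

Fix abelian normal subgroups $T_1,\dots,T_r$ of $G$. The desired conclusion is the following.

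> **(∗)** There are an effective $\delta>0$ and a nonzero polynomial $P$ such that
> $$N(X)=X^{1/a}P(\log X)+O(X^{1/a-\delta}),$$
> $$\max_{j,\psi}\sum_{\substack{\tau\subset T_j\\ \text{minimal}}}b_\tau(\psi)\ \le\ 1+\deg P\ \le\sum_{\tau\text{ minimal}}b_\tau .$$

Choose $\alpha_\tau\ge0$ such that
$$L^*(s,\chi)\ll\big(|\operatorname{disc}k_y|\,|\mathfrak f_\chi|\big)^{\alpha_\tau(1-\sigma)^++\epsilon}(1+|t|)^{O(1)}\qquad(\sigma>1/2).\tag{1}$$
Here $\psi$ is any surjection, $y\in\tau\subset T_j$, and $\chi$ is any Hecke character of $k_y$ of order dividing $\exp T_j$ that is unramified at primes not dividing $\#T_j$. The convexity bound allows $\alpha_\tau=1/2$.

For types $\kappa,\tau$, let $\operatorname{ind}(\kappa,\tau)$ be $\#\tau$ minus the number of orbits of $y(\mu)$ acting on $\tau$ by conjugation, for any $y\in\kappa$. Let $\Omega_j$ be the open convex set
$$\sigma_\tau>\tfrac12\quad(\tau\subset T_j),\qquad 
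\sigma_\kappa>1+\sum_{\tau\subset T_j}\alpha_\tau\operatorname{ind}(\kappa,\tau)(1-\sigma_\tau)^+\quad(\kappa\not\subset T_j).$$
Let $\Omega$ be the convex hull of $\bigcup_j\Omega_j$, and let $\mathcal J$ be the set of types lying in some $T_j$.

**Theorem A** (Alberts–Bucur [AB, Theorem 6.1]).

1. *The function $D(\mathbf s)\prod_{\tau\in\mathcal J}(s_\tau-1)^{b_\tau}$ extends holomorphically to $\operatorname{Re}\mathbf s\in\Omega$.*
2. *If $\mathbf w/a\in\Omega$, then (∗) holds.*

**Theorem B.** *If every minimal type lies in some $T_j$, then (∗) holds.*

Theorem B contains both conditional theorems of [AB, §1.6], including their power savings, with no analytic hypothesis. In particular it applies to every inertial height on a group of class 2, since each $g$ lies in the abelian normal subgroup $\langle g,Z(G)\rangle$.

Three remarks relate Theorem A to its original wording.

- The series of [AB] also has variables for wild ramification. It is a finite combination of our series $D$, with coefficients entire in those variables.
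- Their coefficient $M_{\kappa,\tau}$ is $\alpha_\tau[k(\zeta_\tau):k]$ times the index on one conjugacy class in $\tau$. This is at least $\alpha_\tau\operatorname{ind}(\kappa,\tau)$, so our choice can only enlarge the region.
- Their displayed definition of the region omits the positive parts. We follow their proof, which identifies the region by the inequalities with positive parts. For part 2 the reading is immaterial: under either one, the hypothesis implies that of Theorem B.

### 1.3 Previous work and what is new

Wright [Wr] counted abelian extensions. Klüners and Malle [KM] proved the weak Malle conjecture for nilpotent Galois extensions. Koymans and Pagano [KP] obtained asymptotics for these when the minimal elements are central, and [ALOWW] treats minimal elements lying in one abelian normal subgroup. Shankar and Varma [SV] counted octic $D_4$-fields.

The only proof of Theorem A that I know is that of [AB, §§2–4, 6]. It imports results from [AO], [Al], [KW] and [ALOWW], and uses Bochner's tube theorem and a multivariable Phragmén–Lindelöf principle. The hull condition is checked there for about thirty nilpotent groups, using subconvexity and mostly by computer. In general it is deduced from a Lindelöf-type hypothesis.

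Zero-free half-planes for Hecke $L$-functions have since been announced [O, ZF]. A half-plane uniform over fields of bounded degree implies that hypothesis, so such work, added to [AB], offers another route to Theorem B. Our claim is therefore a much simpler proof of both theorems. There are three simplifications.

1. **Cells replace fibres (§3).** We twist only by the subgroup generated by types that actually occur, and freeze all other inertia. Surjectivity becomes automatic and the bad Euler factors disappear. The same formula gives the lower bound for $\deg P$.
2. **A geometric mean does the gluing (§4).** One Fourier transform gives both the continuation and its growth.
3. **An average replaces pointwise bounds (§5).** This removes subconvexity, the hull computations and the Lindelöf hypothesis. Theorem A does not need this section.

The strategy of continuing in several directions and taking a convex hull is due to [AB]. The use of duality follows [Wr, AO], and the representations in §3 come from [Al]. Lemma 1 is essentially in [KW], and Lemma 4 is the classical Fourier argument for tube domains [SW, Ch. III]. Section 5 uses the large sieve idea of [DK] and, like [TZ], substitutes an average over Artin representations for a pointwise hypothesis. We prove everything that we use from these sources.

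Like [AB], we do not determine $\deg P$ in general. We do not treat their separate results for non-nilpotent groups or their numerical exponents for particular groups.

## 2. Preliminaries

Besides basic class field theory and the formalism of Artin $L$-functions and conductors, we use five classical facts.

**(F1)** There is a surjection $G_k\to G$ (Shafarevich; [NSW, Theorem 9.6.1]). This is needed only to know that there is something to count.

**(F2)** Let $M$ be a finite $G_k$-module killed by $d$, and put $M^*=\operatorname{Hom}(M,\mu)$. Call a class in $H^1(G_v,M)$ *unramified* if it vanishes on $I_v$. Let $\mathbf A(M)$ be the restricted product of the $H^1(G_v,M)$ with respect to the unramified subgroups. The local Tate pairings make $\mathbf A(M)$ and $\mathbf A(M^*)$ Pontryagin dual, and the images of $H^1(G_k,M)$ and $H^1(G_k,M^*)$ are exact annihilators (Poitou–Tate; [Mi, I.4.10]).

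At finite $v\nmid\#M$ the unramified subgroups are also exact annihilators. Indeed, they are orthogonal because $\widehat{\mathbb Z}$ has cohomological dimension 1. Their orders $\#H^0(G_v,M)$ and $\#H^0(G_v,M^*)$ have product $\#H^1(G_v,M)$, by the local Euler characteristic formula.

**(F3)** For $\mathfrak p\notin S$, the Kummer class $(\varpi)\in H^1(G_{\mathfrak p},\mu)$ pairs with an unramified character $\xi:G_{\mathfrak p}\to\mathbb Z/d$ to give $\exp(2\pi i\,\xi(\mathrm{Fr}_{\mathfrak p})/d)$ [Se1, XIV §1]. This fixes our sign convention for the pairings.

**(F4)** For a finite-order Hecke character $\chi$ of a field $K$ of bounded degree, $L(s,\chi)$ is entire, except for a simple pole at $1$ when $\chi$ is trivial. For $\sigma\ge1/2$ we have $L^*(s,\chi)\ll(|\operatorname{disc}K|\,|\mathfrak f_\chi|(1+|t|))^{O(1)}$ [IK, Ch. 5].

**(F5)** Every irreducible representation of a finite supersolvable group is induced from a one-dimensional character of a subgroup [Se2, §8.5].

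For a finite set of places $\Sigma\supseteq S$, put $q(\Sigma)=\prod_{\mathfrak p\in\Sigma\setminus S}|\mathfrak p|$. We often use the divisor bound $O(1)^{\#\Sigma}\ll q(\Sigma)^\epsilon$. Call a homomorphism from $G_k$ to a finite group *admissible* if the image of $G_{k(\mu)}$ is nilpotent.

**Lemma 1.** *For a fixed finite group $W$, there are $O(q(\Sigma)^\epsilon)$ admissible homomorphisms $G_k\to W$ unramified outside $\Sigma$.*

*Proof.* A homomorphism is determined by its restriction to $G_{k(\mu)}$ and its values on a fixed set of coset representatives. So we may replace $k$ by $k(\mu)$ and assume that $W$ is nilpotent and nontrivial.

Let $Z\subseteq W$ be central of prime order. Two homomorphisms that agree modulo $Z$ differ by a homomorphism to $Z$. Up to one of finitely many everywhere unramified characters, this is determined by its restrictions to inertia at the places over $\Sigma$. Each restriction has $O(1)$ possibilities. Induction on $\#W$ gives the bound $O(1)^{\#\Sigma}$. ∎

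In particular, $D(\mathbf s)$ converges absolutely when all $\sigma_\tau>1$.

For an Artin representation $\rho$ unramified at $\mathfrak p$, put $\lambda_\rho(\mathfrak p)=\operatorname{tr}\rho(\mathrm{Fr}_{\mathfrak p})$.

**Lemma 2.** *Let $\rho_i$ be boundedly many Artin representations of bounded dimension, unramified outside $\Sigma$. Then*
$$\prod_{\mathfrak p\notin\Sigma}\Big(1+\sum_i\lambda_{\rho_i}(\mathfrak p)|\mathfrak p|^{-s_i}\Big)=R(\mathbf s)\prod_iL(s_i,\rho_i),$$
*with $R$ holomorphic for $\min\sigma_i>1/2$. For $\min\sigma_i\ge\sigma_0>1/2$ we have $R\ll q(\Sigma)^\epsilon$. The same bound holds for $1/R$ wherever every factor on the left has modulus at least $1/2$.*

*Proof.* The Euler factors of $R$ outside $\Sigma$ are $1+O(|\mathfrak p|^{-2\sigma_0})$. Each local $L$-factor is bounded above and away from zero. ∎

## 3. Cells

Let $\mathcal T$ be a set of types lying in one $T_j$. Let $T\subseteq T_j$ be the subgroup generated by the images of their members. It is normal in $G$.

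Let $\psi_0$ be a surjection. Let $\Sigma$ consist of $S$ and the primes at which $\psi_0$ ramifies with type outside $\mathcal T$. The *cell* $C=C(\psi_0,\mathcal T)$ is the set of homomorphisms $\psi:G_k\to G$ such that:

- **(C1)** $\psi\equiv\psi_0\pmod T$;
- **(C2)** $\psi|_{I_v}$ and $\psi_0|_{I_v}$ are conjugate under $T$ for each $v\in\Sigma$;
- **(C3)** the set of types of $\psi$ at primes outside $\Sigma$ is exactly $\mathcal T$.

*Every $\psi\in C$ is surjective.* Its image $G'$ satisfies $G'T=G$. Since $T$ is abelian, $G'\cap T$ is therefore normal in $G$. By (C3) it contains the image of one member of each $\tau\in\mathcal T$, hence of every member. So $T\subseteq G'$ and $G'=G$.

We now compute
$$Z_C(\mathbf s)=\sum_{\psi\in C}\prod_{\tau\in\mathcal T}n_\tau(\psi)^{-s_\tau}.$$

Let $M$ be $T$, written additively, with $G_k$ acting by conjugation through $\psi_0$. It is unramified outside $\Sigma$. Composition gives a $G_k$-invariant pairing
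$$[\ ,\ ]:M^*\times\operatorname{Hom}(\mu,M)\to\operatorname{End}(\mu)=\mathbb Z/d\hookrightarrow\mathbb C^\times,$$
where the last map sends $1$ to $e^{2\pi i/d}$.

For a cocycle $h:G_k\to M^*$ and $\tau\in\mathcal T$, define a representation on the space with basis $(\mathbf v_y)_{y\in\tau}$ by
$$\rho_{h,\tau}(\gamma)\mathbf v_y=[h(\gamma),\gamma y]\,\mathbf v_{\gamma y}.$$
It is a sum of $b_\tau(\psi_0)$ representations, one for each orbit, induced from the characters $\chi_{h,y}(\gamma)=[h(\gamma),y]$ of $G_{k_y}$. Changing $h$ by a coboundary conjugates $\rho_{h,\tau}$ by a diagonal matrix and does not change $\chi_{h,y}$.

The representation $\rho_{h,\tau}$ factors through the homomorphism
$$\phi_h:G_k\to W_T:=\operatorname{Hom}(T,\mu)\rtimes(G/T\times\operatorname{Aut}\mu)$$
given by $h$, $\psi_0$ and the cyclotomic character. Since $G$ is nilpotent, $T$ has a $G$-stable filtration whose quotients have prime order and trivial action. The same is true of $\operatorname{Hom}(T,\mu)$, on which $\operatorname{Aut}\mu$ acts by scalars. Hence $T\rtimes G/T$ is nilpotent, $\phi_h$ is admissible, and $W_T$ is supersolvable.

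**Proposition 3.** *There are an integer $1\le z\ll q(\Sigma)^\epsilon$ and a finite group $\mathcal H\subseteq H^1(G_k,M^*)$, whose members are unramified at all primes not dividing $\#T$, such that*
$$Z_C(\mathbf s)=\frac z{\#\mathcal H}\sum_{h\in\mathcal H}c_h\sum_{\mathcal B\subseteq\mathcal T}(-1)^{\#(\mathcal T\setminus\mathcal B)}\prod_{\mathfrak p\notin\Sigma}\Big(1+\sum_{\tau\in\mathcal B}\lambda_{\rho_{h,\tau}}(\mathfrak p)|\mathfrak p|^{-s_\tau}\Big)\tag{2}$$
*when all $\sigma_\tau>1$. Each $c_h$ is a finite product of values of the characters $\overline{\chi}_{h,y}$ with $y\in\tau\in\mathcal T$.*

*Proof.* Let $U\subseteq\mathbf A(M)$ be the open subgroup of everywhere unramified classes, and let $\mathcal H\subseteq H^1(G_k,M^*)$ be its annihilator. By (F2), its members are unramified as claimed. It is finite by Lemma 1 applied to $\phi_h$.

Let $z$ be the number of cocycles $f:G_k\to M$ whose classes localize into $U$. Each gives a homomorphism $(f,\psi_0\bmod T):G_k\to T\rtimes G/T$ unramified outside $\Sigma$. So $z\ll q(\Sigma)^\epsilon$.

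By (F2), the characters of $\mathbf A(M)$ that kill both $U$ and the global classes are the $\langle\cdot,h\rangle$ with $h\in\mathcal H$. By orthogonality, the number of cocycles localizing into a coset $x+U$ is
$$\frac z{\#\mathcal H}\sum_{h\in\mathcal H}\langle x,h\rangle.\tag{3}$$

The homomorphisms satisfying (C1) are the products $\psi=f\psi_0$ with $f:G_k\to M$ a cocycle. Condition (C2) says that the class of $f$ is unramified at $\Sigma$. For $\mathfrak p\notin\Sigma$, write $\psi|_{I_{\mathfrak p}}=y_{\mathfrak p}\circ\theta_{\mathfrak p}$ and $\psi_0|_{I_{\mathfrak p}}=y^0_{\mathfrak p}\circ\theta_{\mathfrak p}$. Both $y_{\mathfrak p}$ and $y^0_{\mathfrak p}$ are $G_{\mathfrak p}$-equivariant maps $\mu\to M$, because $\theta_{\mathfrak p}$ is equivariant.

Now prescribe equivariant maps $y_{\mathfrak p}$, almost all zero. The corresponding $f$ are those localizing into $x+U$, where $x_v=0$ for $v\in\Sigma$ and $x_{\mathfrak p}=(y_{\mathfrak p}-y^0_{\mathfrak p})_*(\varpi)$ otherwise. By (F3) and functoriality of the cup product,
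$$\langle x,h\rangle=c_h\prod_{\mathfrak p\notin\Sigma}[h(\mathrm{Fr}_{\mathfrak p}),y_{\mathfrak p}],\qquad c_h=\prod_{\mathfrak p\notin\Sigma}[h(\mathrm{Fr}_{\mathfrak p}),y^0_{\mathfrak p}]^{-1}.$$

The sum of $[h(\mathrm{Fr}_{\mathfrak p}),y]$ over the $\mathrm{Fr}_{\mathfrak p}$-fixed $y\in\tau$ is $\lambda_{\rho_{h,\tau}}(\mathfrak p)$. So summing (3), with weight $\prod n_\tau^{-s_\tau}$, over all $(y_{\mathfrak p})$ with types in $\mathcal B$ gives the Euler products in (2). Inclusion–exclusion on $\mathcal B$ imposes (C3). ∎

### Summing over cells

Put
$$F(\mathbf s)=D(\mathbf s)\prod_{\tau\in\mathcal J}(1-1/s_\tau)^{b_\tau}.$$

Fix a set $\mathcal T_0$ of types lying in one $T_j$. To each surjection $\psi_0$ attach the cell $C(\psi_0,\mathcal T)$, where $\mathcal T$ consists of the types in $\mathcal T_0$ that occur in $\psi_0$. This cell contains $\psi_0$, and all its members give the same cell. So these cells partition each family of surjections.

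On a cell, $n_\kappa$ is constant for $\kappa\notin\mathcal T_0$, and $q(\Sigma)=\prod_{\kappa\notin\mathcal T_0}n_\kappa$. A cell with given $\Sigma$ is determined by $\mathcal T$, by $\psi_0\bmod T$, and by the restrictions $\psi_0|_{I_v}$ for $v\in\Sigma$. By Lemma 1,
$$\text{there are }O(q(\Sigma)^\epsilon)\text{ cells with given }\Sigma.\tag{4}$$

Write $F=\sum_CF_C$ accordingly. The pole of $L(s,\rho_{h,\tau})$ has order at most $b_\tau$, and $|1-1/s|\le1$ for $\sigma\ge1/2$. So by (2) and Lemma 2, each $F_C$ is holomorphic when all $\sigma_\tau>1/2$. Locally uniformly in $\boldsymbol\sigma$, it satisfies
$$F_C(\mathbf s)\ll\prod_{\kappa\notin\mathcal T_0}n_\kappa^{-\sigma_\kappa+\epsilon}\cdot\max_{h\in\mathcal H}\prod_{\tau\in\mathcal T}\big(1+|L^*(s_\tau,\rho_{h,\tau})|\big).\tag{5}$$

## 4. Proof of Theorem A

Let $n$ be the number of types. Call an open convex set $V$, with $(2,\infty)^n\subseteq V\subseteq(1/2,\infty)^n$, *good* if the following holds for every family. The function $F$ extends holomorphically to $\operatorname{Re}\mathbf s\in V$, and for some integer $A\ge0$ we have $F(\mathbf s)\ll(1+|\mathbf t|)^A$, locally uniformly in $\boldsymbol\sigma$.

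**Lemma 4.** *The convex hull $V$ of finitely many good sets $V_i$ is good.*

*Proof.* Put $F_1=F\prod_\tau s_\tau^{-A-2}$, so that $F_1\ll\prod_\tau(1+|t_\tau|)^{-2}$ over each $V_i$. For $\mathbf u\in\mathbb R^n$ define
$$\Phi(\mathbf u)=(2\pi)^{-n}\int_{\mathbb R^n}F_1(\boldsymbol\sigma+i\mathbf t)\,e^{(\boldsymbol\sigma+i\mathbf t)\cdot\mathbf u}\,d\mathbf t.$$
By Cauchy's theorem in each variable, this does not depend on $\boldsymbol\sigma\in V_i$. It does not depend on $i$ either, since every $V_i$ contains $(2,\infty)^n$. Hence
$$\Phi(\mathbf u)\ll_{\boldsymbol\sigma}e^{\boldsymbol\sigma\cdot\mathbf u}$$
for every $\boldsymbol\sigma\in\bigcup V_i$. Taking weighted geometric means gives the same bound for every $\boldsymbol\sigma\in V$.

Applying this at the corners of a small cube around $\boldsymbol\sigma$ shows that $\Phi(\mathbf u)e^{-\boldsymbol\sigma\cdot\mathbf u}$ decays exponentially. Thus $\int\Phi(\mathbf u)e^{-\mathbf s\cdot\mathbf u}\,d\mathbf u$ is holomorphic over $V$, and bounded locally uniformly in $\boldsymbol\sigma$. By Fourier inversion it extends $F_1$. ∎

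**Lemma 5.** *If every minimal type lies in some $T_j$, and $\mathbf w/a$ lies in a good set, then (∗) holds.*

*Proof.* The series $Z(s)=\sum_\psi H(\psi)^{-s}$, over surjections, converges for $\sigma>1/a$. It is a finite sum of terms $H_S^{-s}D(s\mathbf w)$. For small $0<\eta<1/a$, it therefore continues to $\sigma\ge1/a-\eta$ with polynomial growth in vertical strips. Its only possible pole there is at $1/a$, and has order at most $\sum_{\tau\text{ minimal}}b_\tau$.

We apply Landau's differencing argument. Define $P$ by
$$X^{1/a}P(\log X)=\operatorname{Res}_{s=1/a}Z(s)X^s/s.$$
For a large integer $\ell$, shifting the contour gives
$$\frac1{\ell!}\sum_\psi\big((X-H(\psi))^+\big)^\ell=\operatorname{Res}_{s=1/a}\frac{Z(s)X^{s+\ell}}{s(s+1)\cdots(s+\ell)}+O(X^{\ell+1/a-\eta}).$$
The left side is the $\ell$-fold integral of the nondecreasing function $N$. So $N(X)$ lies between its backward and forward $\ell$-th difference quotients with step $Y=X^{1-\eta/(\ell+1)}$. Both quotients equal
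$$X^{1/a}P(\log X)+O\big(YX^{1/a-1+\epsilon}+Y^{-\ell}X^{\ell+1/a-\eta}\big).$$
This proves the asymptotic formula for any $\delta<\eta/(\ell+1)$. The good sets and growth exponents found below are effective, so $\delta$ is too.

It remains to bound the order of the pole from below. Take any surjection $\psi_0$, which exists by (F1), and any $T_j$ containing a minimal type. Let $\mathcal T$ be the set of minimal types in $T_j$. Put $b=\sum_{\tau\in\mathcal T}b_\tau(\psi_0)\ge1$ and $C=C(\psi_0,\mathcal T)$.

Set all variables in (2) equal to $s$. By Lemma 2 and (F4), the term indexed by $(h,\mathcal B)$ has a pole of order less than $b$ at $1$, unless $\mathcal B=\mathcal T$ and all the $\chi_{h,y}$ are trivial. In that case it equals the term $(0,\mathcal T)$. That term is a product of $b$ Dedekind zeta functions and a function $R$. We have $R(1)\ne0$ by Lemma 2, since the traces are nonnegative. So nothing cancels, and $Z_C(s,\dots,s)$ has a pole of order exactly $b$.

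On $C$, the height is a constant times $\prod_{\tau\in\mathcal T}n_\tau^a$. Hence $Z(\sigma)\gg Z_C(a\sigma,\dots,a\sigma)$ as $\sigma\downarrow1/a$. So $P\ne0$ and $1+\deg P\ge b$. ∎

**Proof of Theorem A.** Use the cells for which $\mathcal T_0$ is the set of all types in $T_j$. Each $h\in\mathcal H$ restricts to a coboundary on inertia at primes not dividing $\#T$. So the characters $\chi_{h,y}$ are unramified there, and (1) applies to them.

For the same reason, at $\mathfrak p\notin S$ the restriction of $\rho_{h,\tau}$ to $I_{\mathfrak p}$ is the permutation representation on $\tau$. Its conductor exponent at a prime of type $\kappa$ is therefore $\operatorname{ind}(\kappa,\tau)$. The exponents at $S$ are bounded. By the formula for the conductor of an induced representation, (1) gives
$$L^*(s_\tau,\rho_{h,\tau})\ll(1+|t_\tau|)^{O(1)}\prod_{\kappa\notin\mathcal T_0}n_\kappa^{\alpha_\tau\operatorname{ind}(\kappa,\tau)(1-\sigma_\tau)^++\epsilon}.$$

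Insert this in (5). Over a compact subset of $\Omega_j$, and for small $\epsilon$, the exponent of each $n_\kappa$ is less than $-1$. By (4), $\sum_CF_C$ converges locally uniformly, with polynomial growth. Thus each $\Omega_j$ is good, and Lemma 4 proves part 1.

If $\kappa\notin\mathcal J$, then $\sigma_\kappa>1$ throughout $\Omega$. So $\mathbf w/a\in\Omega$ forces every minimal type to lie in $\mathcal J$, and Lemma 5 proves part 2. ∎

## 5. Proof of Theorem B

Let $\mathcal R$ be the set of isomorphism classes of nontrivial irreducible constituents of all the $\rho_{h,\tau}$, over all cells. They have dimension at most $d$. Let $q(\rho)$ be the product of the norms of the primes outside $S$ at which $\rho$ ramifies. Put $\mathcal R(Q)=\{\rho\in\mathcal R:q(\rho)\le Q\}$.

Each $\rho\in\mathcal R$ is an admissible surjection onto a subquotient of some $W_T$, followed by a faithful irreducible representation. There are finitely many such subquotients and representations. So Lemma 1 gives
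$$\#\mathcal R(Q)\ll Q^{1+\epsilon}.\tag{6}$$

Let $\rho\ne\rho'$ lie in $\mathcal R(Q)$. Both $\rho$ and $\rho\otimes\overline{\rho'}$ have supersolvable image of bounded order, conductor $\ll Q^{O(1)}$, and no trivial constituent. By (F4) and (F5), their $L$-functions are entire, and
$$L(s,\rho),\ L(s,\rho\otimes\overline{\rho'})\ll(Q(1+|t|))^A\qquad(\sigma\ge1/2)\tag{7}$$
for an integer $A=A(k,G)\ge1$.

**Lemma 6.** *For every sufficiently small $\delta>0$, uniformly for $\sigma\ge1-\delta$ and $Q\ge1$,*
$$\sum_{\rho\in\mathcal R(Q)}|L(s,\rho)|^d\ll_\delta Q^{1+\delta/(4d)}(1+|t|).$$

*Proof.* We bound the $m$-th moment with a loss $Q^{B\delta}$, where $B$ is independent of $m$, and then use Hölder's inequality. Fix an integer $m\ge1$ and $\delta\le1/(24(mA+3))$. Implied constants may depend on both.

Redefine $\lambda_\rho(\mathfrak p)$ to be $0$ if $\mathfrak p\in S$, if $\rho$ ramifies at $\mathfrak p$, or if $|\mathfrak p|\le(2md)^2$. Extend $\lambda_\rho$ to a multiplicative function supported on squarefree ideals. With $\omega(\mathfrak n)$ the number of prime factors, put
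$$E_\rho(s)=\sum_{\mathfrak n}m^{\omega(\mathfrak n)}\lambda_\rho(\mathfrak n)|\mathfrak n|^{-s}.$$
By Lemma 2, $E_\rho(s)=R(s)L(s,\rho)^m$ with $R^{\pm1}\ll Q^\delta$ for $\sigma\ge2/3$.

Fix $s$ with $\sigma\ge1-\delta$. Choose $u_\rho$ of modulus 1 with $u_\rho E_\rho(s)=|E_\rho(s)|$, and put
$$\beta(\mathfrak n)=\sum_{\rho\in\mathcal R(Q)}u_\rho\lambda_\rho(\mathfrak n).$$

*Step 1: the mean square of $\beta$.* For $\rho\ne\rho'$, Lemma 2 compares $\sum\lambda_\rho(\mathfrak n)\overline{\lambda_{\rho'}(\mathfrak n)}|\mathfrak n|^{-z}$ with $L(z,\rho\otimes\overline{\rho'})$. Integrate this series against $\Gamma(z)x^z$ and move to $\operatorname{Re}z=2/3$. By (7),
$$\sum_{\mathfrak n}\lambda_\rho(\mathfrak n)\overline{\lambda_{\rho'}(\mathfrak n)}\,e^{-|\mathfrak n|/x}\ll Q^{A+1}x^{2/3}.$$
For $\rho=\rho'$ the sum is $O(x^{1+\delta})$ by the divisor bound. Expanding $\sum|\beta(\mathfrak n)|^2e^{-|\mathfrak n|/x}$ and using (6), we get
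$$\sum_{|\mathfrak n|\le x}|\beta(\mathfrak n)|^2\ll(Qx)^{1+\delta}+Q^{A+4}x^{2/3}\ll(Qx)^{1+\delta}\qquad\text{for }x\ge Y:=Q^{3A+9}.\tag{8}$$

*Step 2: the $m$-th moment.* Put $X=(Q(1+|t|))^{6(mA+3)}$. Integrate $E_\rho(s+z)\Gamma(z)X^z$ and move to $\operatorname{Re}z=-1/6$. By (7),
$$E_\rho(s)=\sum_{\mathfrak n}m^{\omega(\mathfrak n)}\lambda_\rho(\mathfrak n)|\mathfrak n|^{-s}e^{-|\mathfrak n|/X}+O(Q^{-2}).$$
Multiplying by $u_\rho$ and summing gives
$$\sum_\rho|E_\rho(s)|\ll1+\sum_{\mathfrak n}m^{\omega(\mathfrak n)}|\beta(\mathfrak n)|\,|\mathfrak n|^{\delta-1}e^{-|\mathfrak n|/X}.$$

By (6) and the divisor bound, the terms with $|\mathfrak n|\le Y$ contribute $O(Q^{1+\delta}Y^{2\delta})$. By Cauchy–Schwarz and (8), a block $x/2<|\mathfrak n|\le x$ with $x\ge Y$ contributes
$$O\big(Q^{(1+\delta)/2}x^{2\delta}e^{-x/(2X)}\big).$$
These dyadic blocks total $O(Q^{(1+\delta)/2}X^{2\delta})$. Our bound on $\delta$ gives $X^{2\delta}\le(Q(1+|t|))^{1/2}$. Since $|L(s,\rho)|^m\ll Q^\delta|E_\rho(s)|$, we conclude that
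$$\sum_{\rho\in\mathcal R(Q)}|L(s,\rho)|^m\ll Q^{1+B\delta}(1+|t|),\qquad B=6A+20.$$

*Step 3: Hölder.* Take $m=8d^2B$. By Hölder's inequality and (6), the $d$-th moment is $\ll Q^{1+\epsilon+\delta/(8d)}(1+|t|)$. Take $\epsilon=\delta/(8d)$. ∎

**Proof of Theorem B.** Choose $\delta$ small enough for Lemma 6, and such that $w_\kappa/a>1+\delta/d$ for every non-minimal type $\kappa$. For a minimal type $\tau$, we claim that
$$V_\tau=\{\sigma_\tau>1-\delta,\quad\sigma_\kappa>1+\delta/d\ \text{ for all }\kappa\ne\tau\}$$
is good.

Use the cells for $\mathcal T_0=\{\tau\}$. The function $L^*(s,\rho_{h,\tau})$ is a product of at most $d$ factors. Each is either $\zeta_k^*(s)$, or $L(s,\rho)$ with $\rho\in\mathcal R$ unramified outside $\Sigma$. So by (4) and (5), over $V_\tau$,
$$\begin{aligned}
\sum_C|F_C(\mathbf s)|&\ll(1+|t_\tau|)^{O(1)}\sum_\Sigma q(\Sigma)^{-1-\delta/(2d)}\Big(1+\sum_{\substack{\rho\in\mathcal R\\ \text{unramified outside }\Sigma}}|L(s_\tau,\rho)|^d\Big)\\
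&\ll(1+|t_\tau|)^{O(1)}\Big(1+\sum_{\rho\in\mathcal R}\frac{|L(s_\tau,\rho)|^d}{q(\rho)^{1+\delta/(2d)}}\Big).
\end{aligned}$$
By Lemma 6 and dyadic summation, this is $\ll(1+|t_\tau|)^{O(1)}$. The series $\sum_CF_C$ thus converges with locally bounded partial sums, so its sum is holomorphic by Montel's theorem. This proves the claim.

Let $\ell<d$ be the number of minimal types. Start from $\mathbf w/a$, add $\delta/\ell$ to every minimal coordinate, and then subtract $\delta$ from the $\tau$-coordinate. The resulting point lies in $V_\tau$. As $\tau$ runs over the minimal types, the mean of these $\ell$ points is $\mathbf w/a$. By Lemma 4, $\mathbf w/a$ lies in a good set, and Lemma 5 gives (∗). ∎
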